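\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Pe}{\mathcal P_\eps}
\newcommand{\Ge}{\mathcal G_\eps}
\newcommand{\Hv}{\mathbf H}
\newcommand{\Fe}{\mathbf F_\eps}
\newcommand{\hmu}{\widehat\mu_\eps}
\newcommand{\Le}{|\log\eps|}
\newcommand{\res}{\llcorner}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title[De Giorgi's original phase-field functional]{Gamma-convergence results for De Giorgi's original phase-field approximation of the Willmore functional}
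\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 49J45; Secondary 35B25, 49Q15, 49Q20}
\keywords{$\Gamma$-convergence, Willmore functional, equipartition of energy, varifolds}

\begin{abstract}
The curvature term of De Giorgi's original phase-field functional is known to vanish in the $\Gamma$-limit. We prove, in every dimension, that after multiplication by $|\log\eps|$ it yields an explicit positive multiple of the Willmore functional at sets of class $C^2$. We also prove that, for $C^2$ phase-fields, a bound on the unscaled functional forces equipartition of energy. This answers a question of Bellettini, Freguglia and Picenni.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the sharp interface limit of the energy that De Giorgi proposed in \cite[Conjecture 4]{DG} as an approximation of the Willmore functional. Energies built from the Cahn-Hilliard functional and its gradient have since been used to model membranes, to compute the Willmore flow, and to study rare events for the stochastic Allen-Cahn equation (\textit{e.g.}, \cite{DLW,BMO,KORV}).

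We begin with the definitions. Let $n\geq2$, let $\Omega\subset\R^n$ be open, and let $W\ge0$ be a potential with two consecutive non-degenerate zeros $a<b$ (see Section \ref{sec:gen}). For $u\in C^2(\Omega)$ and $\eps>0$ we set
\begin{align}
\Pe(u)&:=\int_\Omega\Big(\frac\eps2|\nabla u|^2+\frac{W(u)}\eps\Big)dx,\\
\Ge(u)&:=\int_\Omega\Big(\eps\Delta u-\frac{W'(u)}\eps\Big)^2\Big(\frac\eps2|\nabla u|^2+\frac{W(u)}\eps\Big)dx,\label{eq:G}
\end{align}
and both functionals are $+\infty$ elsewhere on $L^1_{\rm loc}(\Omega)$. We write $u_E$ for the function equal to $b$ on $E$ and to $a$ outside $E$, and we put
\begin{equation}\label{eq:const}
c_0:=\int_a^b\sqrt{2W(s)}\,ds,\qquad \frac1\kappa:=\frac1{2\sqrt{W''(a)}}+\frac1{2\sqrt{W''(b)}}.
\end{equation}
De Giorgi conjectured, for a periodic potential, that the $\Gamma$-limit of $\Pe+\Ge$ at $u_E$, with $\partial E$ of class $C^2$, is $\int_{\Omega\cap\partial E}(c_0+k|\Hv_{\partial E}|^2)\,d\Ha^{n-1}$ for some constant $k$.

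Let us review what is known. The functionals $\Pe$ $\Gamma$-converge to $c_0$ times the perimeter \cite{MM}. Most later work deals with the modified functional $\mathcal W_\eps$ of Bellettini and Paolini \cite{BePa}, in which the second factor in \eqref{eq:G} is replaced by $1/\eps$. After the partial results of \cite{BeMu05,Mos}, R\"oger and Sch\"atzle \cite{RS} proved the modified conjecture for $n=2,3$; see also \cite{NT} for $n=2$. Nguyen and Wang \cite{NW} obtained compactness in higher dimensions under an $L^q$-bound, $q>n-1$, on a diffuse mean curvature.

The original functional was studied by Bellettini, Freguglia and Picenni \cite{BFP}, whose work is the closest to ours. They proved that the conjecture holds with $k=0$, so that $\Ge$ leaves no trace in the limit. They then asked whether a bound on $\Pe+\Ge$ at least forces the discrepancy
\[
\frac\eps2|\nabla u_\eps|^2-\frac{W(u_\eps)}\eps
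\]
to vanish. They proved this for radial functions away from the origin, and pointed out that the question is open even for smooth functions.

We answer this question affirmatively for $C^2$ phase-fields, and we find the scale at which $\Ge$ does detect curvature. In every dimension,
\begin{equation}\label{eq:intro}
\Gamma\text{-}\lim_{\eps\to0}\big(\Pe+\Le\,\Ge\big)(u_E)=\int_{\Omega\cap\partial E}\big(c_0+\kappa c_0^2|\Hv_{\partial E}|^2\big)\,d\Ha^{n-1}
\end{equation}
at sets of class $C^2$. Thus De Giorgi's formula holds with a positive constant once a logarithm is inserted. To our knowledge \eqref{eq:intro} is new even in the plane and for radial functions.

The logarithm has a simple heuristic explanation. An interface of mean curvature $H$ must be held in place by a force $c_0H$. The functional $\Ge$ charges the square of the density of this force, whose profile across the interface is free. It is therefore best to spread the force evenly over the layer $\{W(u)\gg\eps\}$, which has width $\eps\Le/\kappa$. This costs $\kappa c_0^2H^2/\Le$.

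We now describe the obstructions to a proof. The weight in $\Ge$ degenerates at the wells, and a bound on $\Ge$ gives no bound on $\mathcal W_\eps$, so the results of \cite{RS} do not apply. Moreover, the constant $\kappa$ is determined by level sets at distance as small as $\sqrt\eps$ from the wells. These carry no energy in the limit, and yet we need a sharp bound on their size.

Our starting point is an idea of Mugnai \cite{Mu}, who compares the matrix
\begin{equation}\label{eq:matrix}
\eps\nabla^2u-\frac{W'(u)}\eps\,\nu\otimes\nu,\qquad \nu=\frac{\nabla u}{|\nabla u|},
\end{equation}
introduced in \cite{BeMu10}, with its trace. A bound on the matrix controls the curvature of the level sets, which can then be studied one at a time. A bound on the trace does not, as saddle solutions show. The functional $\Ge$ contains only the trace. We show that this gap closes where the discrepancy is positive: there, up to a weight, the trace controls the whole matrix (Lemma \ref{lem:matrix}). Where the discrepancy is negative, the equation itself makes the flux through the level sets decrease towards the wells. Together these two facts control the level sets down to distance $\sqrt\eps$ from the wells (Lemma \ref{lem:tails}), and this is the central step of the paper.

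Lemma \ref{lem:matrix} can also be read as an integral form of Modica's estimate \cite{Mo}. It replaces the maximum principle arguments of \cite{Ch,HT,RS}. The estimates near the wells, the monotonicity formula and the slicing along lines follow the pattern of \cite{Il,HT,RS}. For integrality we use Allard's strong constancy lemma \cite{Al86,DDG}.

Section \ref{sec:not} contains notation and background on varifolds, and Section \ref{sec:known} recalls the known results on diffuse interfaces. The main results are stated in Section \ref{sec:main}. Section \ref{sec:lem} collects the basic estimates, and Sections \ref{sec:p1}--\ref{sec:p3} contain the proofs.

\section{Notation and preliminary results}\label{sec:not}

\subsection{General Notation}\label{sec:gen}
We assume that $W\in C^2(\R,[0,\infty))$, that $W(a)=W(b)=0$, that $W>0$ on $(a,b)$, and that $W''(a),W''(b)>0$. In addition we assume one of the following:
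\begin{itemize}
\item[(W1)] $\inf\{W''(s):s\notin(a,b)\}>0$;
\item[(W2)] $W$ is periodic with period $b-a$.
\end{itemize}
These cover the quartic potential and De Giorgi's potential, respectively. Let $\mathcal Z:=\{W=0\}$. We fix $\rho\in(0,(b-a)/8)$ such that $W''$ is bounded below by a positive constant within distance $2\rho$ of $\mathcal Z$. In that region $W$ and $|W'|^2$ are comparable to $\dist(\cdot,\mathcal Z)^2$.

A \emph{branch} is a set $J=\{z+\varsigma t:0<t<2\rho\}$ with $z\in\{a,b\}$ and $\varsigma=\pm1$, and we put $\kappa_J:=\sqrt{W''(z)}$. Under (W2) it is understood to include its translates by the period. The two branches meeting $(a,b)$ are called \emph{inner}. Under (W1) there are also two \emph{outer} branches.

It is convenient to work with dimensionless quantities. We write $D:=\eps\nabla$, $\Div:=\eps\dive$ and $Lu:=\eps^2\Delta u$, and for $u\in C^2(\Omega)$
\begin{gather*}
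e:=\tfrac12|Du|^2+W(u),\qquad \xi:=\tfrac12|Du|^2-W(u),\\
f:=W'(u)-Lu,\qquad w:=\dist(u,\mathcal Z).
\end{gather*}
\emph{An integral in which no measure is displayed is taken with respect to $\eps^{-1}dx$, and over $\Omega$ unless another domain is indicated.} Thus
\[
\Pe(u)=\int e,\qquad \Ge(u)=\eps^{-2}\int f^2e .
\]
We put $\mu_\eps:=e\,\eps^{-1}dx$ and $\xi_\eps:=\xi\,\eps^{-1}dx$. For $0<r\le\rho$ the \emph{core} $\mathcal C_r$ is the set where $u\in[a+r,b-r]$, modulo the period under (W2). A \emph{cut-off} is a Lipschitz function $\Omega\to[0,1]$ with compact support.

The constants $C,c>0$ depend only on $n$ and $W$. Constants with subscripts, and the symbols $O(\cdot)$ and $o(1)$, may also depend on the energy bound, on the test functions and on any parameter kept fixed as $\eps\to0$.

\subsection{Differential Geometry}
On $\{Du\neq0\}$ let $\nu:=Du/|Du|$ and $P:=I-\nu\otimes\nu$. Elsewhere $\nu$ is a fixed unit vector. On $\{Du\ne0\}$, the second fundamental form and the mean curvature of the level sets, multiplied by $\eps$, are
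\[
A:=\frac{P\,D^2u\,P}{|Du|},\qquad h:=\tr A=\Div\nu .
\]
The matrix \eqref{eq:matrix}, multiplied by $\eps$, is $M:=D^2u-W'(u)\nu\otimes\nu$. It satisfies
\[
\tr M=-f,\qquad M\,Du=D\xi,\qquad PMP=|Du|A .
\]
We shall use the vector field
\begin{equation}\label{eq:Y}
Y:=D^2u\,Du-(Lu)Du=D\xi+f\,Du .
\end{equation}
Where $Du\ne0$ we have $Y/|Du|^2=(\nu\cdot D)\nu-h\nu$, and so
\begin{equation}\label{eq:h}
|h|\le|Y|/|Du|^2 .
\end{equation}
Every $C^1$ vector field $X$ satisfies $\dive\big((X\cdot\nabla)X-X\dive X\big)=\tr((\nabla X)^2)-(\dive X)^2$ in distributions, as one sees by mollification. Taking $X=Du$ and $X=\nu$ gives
\begin{equation}\label{eq:divY}
\Div Y=|D^2u|^2-(Lu)^2,\qquad \Div\frac{Y}{|Du|^2}=|A|^2-h^2\ \text{ on }\{Du\neq0\}.
\end{equation}
Finally, the stress tensor $T:=eI-Du\otimes Du$ satisfies
\begin{equation}\label{eq:T}
T=eP-\xi\,\nu\otimes\nu,\qquad \tr T=(n-1)e-\xi,\qquad \Div T=f\,Du .
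\end{equation}

\subsection{Geometric Measure Theory: varifolds}
We refer to \cite{Si} for $(n-1)$-varifolds $V$, their weight $\|V\|$, their first variation $\delta V$ and their mean curvature $\Hv_V$. We use three known results.
\begin{itemize}
\item[(V1)] (\cite{Al72}, \cite[Theorem 42.4]{Si}) If $\delta V$ is a Radon measure and $\|V\|$ has positive lower $(n-1)$-density $\|V\|$-a.e., then $V$ is rectifiable.
\item[(V2)] (\cite{Me}; see also \cite{Sc}) If $V$ is integral, $\delta V$ is a Radon measure and $\Sigma$ is a $C^2$ hypersurface, then $\Hv_V=\Hv_\Sigma$ at $\|V\|$-a.e.\ point of $\Sigma$.
\item[(V3)] (Besicovitch) Let $\lambda_1,\lambda_2$ be finite measures on $\R^n$, and let $t>0$. If every point of a Borel set $S$ is the centre of a closed ball $B$ of radius at most $1$ with $\lambda_1(B)\le t\lambda_2(B)$, then $\lambda_1(S)\le Ct\lambda_2(\R^n)$.
\end{itemize}
The following is Allard's strong constancy lemma \cite{Al86}. For completeness we include a proof, which follows \cite{DDG}.

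\begin{lemma}\label{lem:allard}
Let $B\subset\R^{n-1}$ be a ball. Let $m_k\ge0$ and the matrix fields $X_k$ be continuous on $B$, and suppose that $\nabla m_k=\dive X_k+b_k$ in distributions. If $m_k$ and $b_k$ are bounded in $L^1(B)$ and $X_k\to0$ in $L^1(B)$, then $\{m_k\}$ is relatively compact in $L^1_{\rm loc}(B)$.
\end{lemma}
\begin{proof}
For $0\le\varphi\in C_c^\infty(B)$ we have $\nabla(\varphi m_k)=\dive(\varphi X_k)+b_k'$, with $b'_k$ bounded in $L^1$ and supported in $B$. If $\Phi$ is the fundamental solution of the Laplacian, then $\varphi m_k=R_k+S_k$, where $R_k:=\nabla\Phi*\dive(\varphi X_k)$ and $S_k:=\nabla\Phi*b_k'$. The sequence $S_k$ is relatively compact in $L^1_{\rm loc}$. The sequence $R_k$ tends to zero in distributions, and also in measure by the weak $(1,1)$ estimate for singular integrals. Since $R_k\geq-|S_k|$, its negative part tends to zero in $L^1_{\rm loc}$. The convergence in distributions then gives $R_k\to0$ in $L^1_{\rm loc}$.
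\end{proof}

\subsection{$\Gamma$-convergence}
All $\Gamma$-limits are taken in $L^1_{\rm loc}(\Omega)$. The lower and upper $\Gamma$-limits of $F_\eps$ at $u$ are the infima of $\liminf F_\eps(u_\eps)$ and of $\limsup F_\eps(u_\eps)$ over all $u_\eps\to u$. Both infima are attained, and both are lower semicontinuous in $u$. When they agree, their value is the $\Gamma$-limit. Families indexed by $\eps$ may also be sequences $\eps_k\to0$.

\section{Preliminary known Results on Diffuse Interfaces}\label{sec:known}
To $u_\eps\in C^2(\Omega)$ we associate the varifold
\[
V_\eps(\varphi):=c_0^{-1}\int\varphi(x,P(x))\,d\mu_\eps(x).
\]
We need the local form of the Modica-Mortola inequality \cite{MM}. It follows from $e\ge|Du|\sqrt{2W(u)}$ and the lower semicontinuity of the total variation.

\begin{theorem}\label{th:MM}
If $u_\eps\to u_E$ in $L^1_{\rm loc}(\Omega)$ and $\mu_\eps\rightharpoonup\mu$ as Radon measures, then $\mu\ge c_0\Ha^{n-1}\res(\Omega\cap\partial^*E)$.
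\end{theorem}

The next result is stated for comparison only.

\begin{theorem}[\cite{BFP}]\label{th:BFP}
Let $\Omega=\R^n$. For every set $E$ of finite perimeter there are $u_\eps\to u_E$ with $\Pe(u_\eps)\to c_0\Ha^{n-1}(\partial^*E)$ and $\Ge(u_\eps)\to0$. If \emph{(W1)} holds, the $u_\eps$ are radial and $\Pe(u_\eps)+\Ge(u_\eps)$ is bounded, then $\xi_\eps\rightharpoonup0$ in $\R^n\setminus\{0\}$.
\end{theorem}

\section{Main Results}\label{sec:main}
Our first result answers the question of \cite{BFP}.

\begin{theorem}\label{th:equi}
Let $\{u_\eps\}\subset C^2(\Omega)$ satisfy
\begin{equation}\label{eq:bound}
\sup_\eps\big(\Pe(u_\eps)+\Ge(u_\eps)\big)<+\infty .
\end{equation}
Then $|\xi_\eps|(K)\to0$ for every compact $K\subset\Omega$.
\end{theorem}

With an additional logarithm the limit of the energy is a generalized hypersurface.

\begin{theorem}\label{th:comp}
Let $\{u_\eps\}\subset C^2(\Omega)$ satisfy
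\begin{equation}\label{eq:logbound}
\sup_\eps\big(\Pe(u_\eps)+\Le\,\Ge(u_\eps)\big)<+\infty .
\end{equation}
Along a subsequence, $V_\eps$ converges to an integral varifold $V$. Its first variation is given by a mean curvature $\Hv_V\in L^2(\|V\|)$, and along this subsequence
\begin{equation}\label{eq:lsc}
\kappa c_0^2\int_\Omega|\Hv_V|^2\,d\|V\|\le\liminf_{\eps\to0}\Le\,\Ge(u_\eps).
\end{equation}
\end{theorem}

The constant in \eqref{eq:lsc} is sharp.

\begin{theorem}\label{th:gamma}
Let $\alpha_\eps>0$ satisfy $\alpha_\eps/\Le\to\alpha\in[0,\infty)$. Let $E\subset\R^n$ be a bounded open set of class $C^2$ with $\Ha^{n-1}(\partial E\cap\partial\Omega)=0$. Then
\[
\Gamma\text{-}\lim_{\eps\to0}\big(\Pe+\alpha_\eps\Ge\big)(u_E)=\int_{\Omega\cap\partial E}\big(c_0+\alpha\kappa c_0^2|\Hv_{\partial E}|^2\big)\,d\Ha^{n-1}.
\]
\end{theorem}

\begin{remark}
Take $W(s)=(1-\cos s)/2$, so that $c_0=4\sqrt2$ and $\kappa=1/\sqrt2$. We obtain De Giorgi's formula in the normalization of \cite{BFP}: for $\lambda>0$ the functionals
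\[
\int_\Omega\Big[\Le\Big(2\eps\Delta u-\frac{\sin u}\eps\Big)^2+\lambda\Big]\Big[\eps|\nabla u|^2+\frac{1-\cos u}\eps\Big]dx
\]
$\Gamma$-converge at $2\pi\chi_E$ to $\int_{\Omega\cap\partial E}\big(8\sqrt2\,\lambda+128\sqrt2\,|\Hv_{\partial E}|^2\big)\,d\Ha^{n-1}$.
\end{remark}

\begin{remark}
The logarithm in \eqref{eq:logbound} cannot be replaced by any $\alpha_\eps=o(\Le)$. Indeed, every finite measure on $\R^n$ is a weak limit of area measures of finite unions of disjoint spheres (compare the construction of a Dirac mass in \cite{BFP}). By the construction in Section \ref{sec:p3} and a diagonal argument, it is therefore a limit of measures $\mu_\eps$ with $\alpha_\eps\Ge(u_\eps)\to0$.
\end{remark}

It is observed in \cite{BFP} that Theorem \ref{th:BFP} refutes Conjecture 5 of \cite{DG}, because the perimeter is subadditive in $\Omega$. With the logarithm, subadditivity fails. Let $\mathcal F^-(E,\Omega)$ and $\mathcal F^+(E,\Omega)$ be the lower and upper $\Gamma$-limits of $\Pe+\Le\Ge$ at $u_E$.

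\begin{corollary}\label{cor:nonlocal}
There are $E\subset\R^2$ and bounded open sets $\Omega_1,\Omega_2$ such that
\[
\mathcal F^-(E,\Omega_1\cup\Omega_2)>\mathcal F^+(E,\Omega_1)+\mathcal F^+(E,\Omega_2).
\]
\end{corollary}

\begin{remark}
Two limitations should be noted. First, the formulations in \cite{BFP} allow phase-fields in $W^{2,1}_{\rm loc}$. We work in $C^2$ and do not treat that larger class. Second, we do not identify the $\Gamma$-limit at non-smooth sets. The rescaled saddle solutions of \cite{Mu} satisfy $\Ge(u_\eps)=0$, so the varifold in Theorem \ref{th:comp} can have transversal crossings.
\end{remark}

\section{Preliminary Lemmata}\label{sec:lem}
Throughout this section \eqref{eq:bound} holds, $u=u_\eps$, and $\Ge$ stands for $\Ge(u_\eps)$. The first lemma shows that the trace of $M$ controls its other entries where the discrepancy is positive.

\begin{lemma}\label{lem:matrix}
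For every $\sigma>0$ and every cut-off $\zeta$,
\begin{equation}\label{eq:mat}
\int\zeta^2(\xi-\sigma)_+|A|^2+\int_{\{\xi>\sigma\}}\zeta^2\,\frac{|Y|^2+|D\xi|^2}{|Du|^2}\le C\int_{\{\xi>\sigma\}}\big(\zeta^2f^2+|D\zeta|^2|Du|^2\big).
\end{equation}
The right-hand side is at most $C\eps^2\Ge/\sigma+O(\eps^2)$, uniformly in $\sigma$.
\end{lemma}
\begin{proof}
The Lipschitz function $\zeta^2(\xi-\sigma)_+$ has compact support in $\{Du\ne0\}$. We use it to test the second identity in \eqref{eq:divY}. By \eqref{eq:Y},
\[
\int_{\{\xi>\sigma\}}\zeta^2\Big[(\xi-\sigma)(|A|^2-h^2)+\frac{|Y|^2-f\,Du\cdot Y}{|Du|^2}\Big]=-2\int\zeta(\xi-\sigma)_+\frac{D\zeta\cdot Y}{|Du|^2}.
\]
Since $W\ge0$, we have $(\xi-\sigma)_+\le|Du|^2/2$. Together with \eqref{eq:h} this gives
\[
\int_{\{\xi>\sigma\}}\zeta^2\Big[(\xi-\sigma)|A|^2+\frac{|Y|^2}{2|Du|^2}\Big]\le\int_{\{\xi>\sigma\}}\zeta\frac{|Y|}{|Du|}\big(\zeta|f|+|D\zeta||Du|\big).
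\]
Now \eqref{eq:mat} follows from Young's inequality and $|D\xi|\le|Y|+|f||Du|$. The last assertion holds because $e>\sigma$ on $\{\xi>\sigma\}$.
\end{proof}

Next we test the definition of $f$ with functions of $u$ that vanish at the wells. Let $\Psi$ be continuous and piecewise $C^1$ with $|\Psi|\le C_1\sqrt W$, and let $\varphi$ be a cut-off. Then
\begin{equation}\label{eq:test}
\int\varphi\big(\Psi'(u)|Du|^2+\Psi(u)W'(u)\big)=\int\Psi(u)\big(\varphi f-D\varphi\cdot Du\big)=O(\eps^{1/2}).
\end{equation}
Indeed, $\int\varphi|f|\sqrt e\le(\eps^2\Ge)^{1/2}(\int\varphi^2)^{1/2}=O(\eps^{1/2})$ and $\int|D\varphi|e=O(\eps)$. The error depends on $\Psi$ only through $C_1$.

\begin{lemma}\label{lem:wells}
Let $\varphi$ be a cut-off and let $\gamma:=1/(3n+6)$. Uniformly in $r\in(0,\rho]$,
\begin{equation}\label{eq:wells}
\int_{\Omega\setminus\mathcal C_r}\varphi\,e\le Cr\int\varphi\,e+O(\eps^{1/2}).
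\end{equation}
Moreover $\xi_\eps^+(K)=O(\eps^\gamma)$ for every compact $K\subset\Omega$.
\end{lemma}
\begin{proof}
For each $z\in\mathcal Z$ let $\Psi(s)=s-z$ when $|s-z|\le r$, and let $\Psi$ return affinely to zero at $|s-z|=2\rho$. Put $\Psi=0$ elsewhere. Then $\Psi W'\ge0$ and $\Psi'\ge-r/\rho$ everywhere, and $\Psi'|Du|^2+\Psi W'\geq ce$ on $\{w<r\}$. So \eqref{eq:test} bounds $\int_{\{w<r\}}\varphi e$ as required.

Under (W1), take also $\Psi=\sqrt W$ on $(b,\infty)$, $\Psi=-\sqrt W$ on $(-\infty,a)$ and $\Psi=0$ on $[a,b]$. Since $|W'|^2\ge cW$ outside $[a,b]$, we obtain $\int_{\{u\notin[a,b]\}}\varphi e=O(\eps^{1/2})$. This proves \eqref{eq:wells}.

Now let $\zeta$ be a cut-off equal to $1$ on $K$, and set $\sigma:=\eps^{1/(n+2)}$ and $v:=\zeta^2(\xi-\sigma)_+$. By Lemma \ref{lem:matrix} and the Cauchy-Schwarz inequality,
\[
\int|\nabla v|\,dx=\int|Dv|=O(\eps\sigma^{-1/2}).
\]
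The set $\{v>0\}$ has Lebesgue measure $O(\eps/\sigma)$. The inequalities of H\"older and Sobolev therefore give
\[
\int v=\eps^{-1}\int v\,dx=O\big((\eps/\sigma)^{1/n}\sigma^{-1/2}\big)=O(\eps^{1/(2n)}).
\]
Finally, $\min\{\xi_+,\sigma\}$ is at most $e$ everywhere and at most $C\sigma r^{-2}e$ on $\mathcal C_r$. Choosing $r=\sigma^{1/3}$ in \eqref{eq:wells}, we get $\int\zeta^2\min\{\xi_+,\sigma\}=O(\eps^\gamma)$.
\end{proof}

The next lemma is the main estimate. It involves a truncation that removes the region where $e\ll\eps$. Fix $\tau\in(0,1]$, put $\sigma:=\tau\eps$, and define
\begin{gather*}
\beta:=\min\{(\xi/\sigma-1)_+,1\},\qquad \chi_1:=\min\{(w/\sqrt\sigma-1)_+,1\},\\
\chi:=1-(1-\chi_1)(1-\beta^2).
\end{gather*}
The function $\chi$ is locally Lipschitz and vanishes where $e=0$. Also
\begin{equation}\label{eq:chi}
w<2\sqrt\sigma\quad\text{and}\quad e\le C\sigma\qquad\text{on }\{\chi<1\}.
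\end{equation}

\begin{lemma}\label{lem:tails}
Given a cut-off $\zeta$, set
\[
\delta:=\tau^{-2}\Ge+\eps^{1/2},\qquad R:=\delta+\int\zeta^2e,\qquad \Theta_J:=\frac1\rho\int_{\{u\in J,\,w>\rho\}}\zeta^2|Du|
\]
for each branch $J$. For all sufficiently small $\eps$,
\begin{gather}
\int\zeta^2|D\chi|\le CR,\label{eq:tail1}\\
\int\zeta^2\chi^2\,\frac{|Du|^2}{e}\le\Le\sum_J\Big(\frac1{2\kappa_J}+o(1)\Big)\big(\Theta_J+C\sqrt{\delta R}\big)+CR.\label{eq:tail2}
\end{gather}
\end{lemma}
\begin{proof}
We have $\Theta_J\le CR$. For small $\eps$, Lemma \ref{lem:matrix} and the definition of $\delta$ give
\begin{equation}\label{eq:inputs}
\int f^2e\le\sigma^2\delta,\qquad\int_{\{\xi>\sigma\}}\zeta^2\frac{|Y|^2+|D\xi|^2}{|Du|^2}\le C\sigma\delta,\qquad|\log\sigma|\int|D\zeta|^2\le\delta .
\end{equation}

\emph{Step 1: the flux through the level sets.} Fix a branch $J$, with data $z,\varsigma$, and put $S(t):=2W(z+\varsigma t)+2\sigma$. On $\{u\in J\}$ we write $S$ for $S(w)$ and define
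\[
p:=\frac{|Du|}{\sqrt S},\qquad Z:=\frac{Dw}{\max\{|Du|,\sqrt S\}}.
\]
Note that $p>1$ exactly when $\xi>\sigma$. The field $Z$ is locally Lipschitz and $|Z|\le1$. Since $Dw=\varsigma Du$ and $\varsigma W'(u)=|W'(u)|$, we have almost everywhere
\begin{equation}\label{eq:divZ}
\Div Z=\frac{|W'(u)|(1-p^2)-\varsigma f}{\sqrt S}\ \text{ on }\{p\le1\},\qquad\Div Z=\varsigma h\ \text{ on }\{p>1\}.
\end{equation}
Consider the flux
\[
\Theta(t):=\int_{\{u\in J,\,w=t\}}\zeta^2\min\{1,p\}\,d\Ha^{n-1},\qquad 0<t<2\rho.
\]
We test $\Div(\zeta^2Z)$ with functions of $w$ and apply the coarea formula. This shows that $\Theta$ is essentially bounded and that, for $t<t'$ outside a null set,
\begin{equation}\label{eq:flux}
\Theta(t')-\Theta(t)=\int_{\{u\in J,\ t<w<t'\}}\Div(\zeta^2Z).
\end{equation}
By the coarea formula we can choose $t_*\in(\rho,2\rho)$, outside this null set, with $\Theta(t_*)\le\Theta_J$. Put
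\begin{gather*}
N_J:=\{u\in J,\ \sqrt\sigma<w<t_*\},\qquad\overline\Theta_J:=\operatorname*{ess\,sup}_{(\sqrt\sigma,t_*)}\Theta,\\
\mathcal D_J:=\int_{N_J}\zeta^2(1-p^2)_+,\qquad Q:=\overline\Theta_J+\mathcal D_J.
\end{gather*}
On $N_J$ the quantities $S$, $W(u)$, $|W'(u)|^2$ and $w^2$ are all comparable.

Set $\ell(p):=p\min\{1,p\}+(1-p^2)_+$, which equals $\max\{1,p\}$. For every non-increasing $k\geq0$, the coarea formula gives
\begin{equation}\label{eq:vol}
\int_{N_J}\zeta^2k(w)\,\ell(p)\le\overline\Theta_J\int_{\sqrt\sigma}^{2\rho}\frac{k(t)}{\sqrt{S(t)}}\,dt+k(\sqrt\sigma)\,\mathcal D_J.
\end{equation}
Since $\ell\ge1$, it follows that
\begin{equation}\label{eq:vol2}
\int_{N_J}\zeta^2\le C|\log\sigma|\,Q,\qquad\int_{N_J}\zeta^2S^{-j}\le C\sigma^{-j}Q\quad(j=1,2).
\end{equation}
By \eqref{eq:divZ} and \eqref{eq:flux}, both $\overline\Theta_J$ and $c\,\mathcal D_J$ are at most $\Theta_J+\mathcal E$, where
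\[
\mathcal E:=\int_{N_J}\zeta^2\frac{|f|}{\sqrt S}+\int_{N_J\cap\{p>1\}}\zeta^2|h|+2\int_{N_J}\zeta|D\zeta| .
\]
In the first integral we use $|f|/\sqrt S\le C|f|\sqrt e\,S^{-1}$. In the second we use $|h|\le S^{-1/2}|Y|/|Du|$, which follows from \eqref{eq:h}. The Cauchy-Schwarz inequality, \eqref{eq:inputs} and \eqref{eq:vol2} then bound each of the three terms by $C\sqrt{\delta Q}$. Hence $Q\le C\Theta_J+C\sqrt{\delta Q}$, and we conclude that
\begin{equation}\label{eq:Q}
\overline\Theta_J+\mathcal D_J\le CR,\qquad\overline\Theta_J\le\Theta_J+C\sqrt{\delta R}.
\end{equation}

\emph{Step 2: the region next to the wells.} Let $N_0:=\{w<4\sqrt\sigma\}$ and
\[
\mathcal V:=\sigma^{-1/2}\int_{N_0}\zeta^2\beta^2|Du|.
\]
Where $\beta>0$ we have $|Du|^2>2\sigma$, so $\int_{N_0}\zeta^2\beta^2\le\mathcal V$. On $N_0\cap\{\sigma<\xi<2\sigma\}$ we also have $|Du|^2\le C\sigma$. Hence \eqref{eq:h} and \eqref{eq:inputs} give
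\begin{equation}\label{eq:Dbeta}
\int_{N_0\cap\{\xi>\sigma\}}\zeta^2\big(h^2+|D\beta|^2\big)\le C\delta .
\end{equation}
For each $z\in\mathcal Z$ let $\Psi(s)=s-z$ when $|s-z|\le2\sqrt\sigma$, and let $\Psi$ return to zero with slope $-1$ at $|s-z|=4\sqrt\sigma$. Put $\Psi=0$ elsewhere. The field $\Psi(u)\zeta^2\beta^2\nu$ is Lipschitz with compact support, so its divergence integrates to zero. Therefore
\begin{align*}
\sqrt\sigma\,\mathcal V\le{}&2\int_{\{2\sqrt\sigma<w<4\sqrt\sigma\}}\zeta^2\beta^2|Du|\\
&+C\sqrt\sigma\int_{N_0}\zeta\beta\big(\zeta|h|+\zeta|D\beta|+|D\zeta|\big).
\end{align*}
Since $p>1$ where $\beta>0$, the first integral is at most $2\sqrt\sigma\sum_J\overline\Theta_J$. By \eqref{eq:inputs} and \eqref{eq:Dbeta}, the second is at most $C\sqrt{\delta\mathcal V}$. It follows that $\mathcal V\le CR$.

\emph{Step 3: conclusion.} We have $D\chi=(1-\beta^2)D\chi_1+2(1-\chi_1)\beta D\beta$. By \eqref{eq:chi}, the first term is bounded by $C$. It vanishes a.e.\ outside $\{\sqrt\sigma<w<2\sqrt\sigma\}$, and by \eqref{eq:vol2} and \eqref{eq:Q} the integral of $\zeta^2$ over this set is at most $CR$. By \eqref{eq:Dbeta}, the second term contributes at most $C\sqrt{\delta\mathcal V}$. This proves \eqref{eq:tail1}.

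For \eqref{eq:tail2}, note that $|Du|^2\le2e$. Hence $\{w\ge\rho\}$ contributes at most $C\int\zeta^2e$, and $\{w\le\sqrt\sigma\}$, where $\chi=\beta^2$, contributes at most $2\mathcal V$. On $N_J$,
\[
\frac{|Du|^2}e\le\frac{|Du|^2}{e+\sigma}+\frac{2\sigma}e=\frac{2p^2}{1+p^2}+\frac{2\sigma}e\le\ell(p)+\frac{C\sigma}S .
\]
We apply \eqref{eq:vol} with $k=1$, together with \eqref{eq:vol2} and \eqref{eq:Q}. It remains to observe that
\[
\int_{\sqrt\sigma}^{2\rho}\frac{dt}{\sqrt{S(t)}}\le\int_{\sqrt\sigma}^{2\rho}\frac{dt}{\sqrt{2W(z+\varsigma t)}}=\Big(\frac1{2\kappa_J}+o(1)\Big)\Le .\qedhere
\]
\end{proof}

We define the truncated energy and the truncated force by
\[
\hmu:=\chi\mu_\eps,\qquad\Fe:=\dive(\chi T)\,\eps^{-1}dx .
\]

\begin{lemma}\label{lem:force}
Let $K\subset\Omega$ be compact and let $\zeta$ be a cut-off. Then
\begin{gather}
(\mu_\eps-\hmu)(K)=O(\eps^{1/2}),\label{eq:trunc}\\
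\int\zeta\,d|\Fe|\le\Ge^{1/2}\Big(\int\zeta^2\chi^2\frac{|Du|^2}e\Big)^{1/2}+C\tau\int\zeta|D\chi|,\label{eq:force}\\
|\Fe|(K)=O(\Lambda_\eps),\qquad\text{where }\Lambda_\eps:=1+(\Le\,\Ge)^{1/2}.\label{eq:force2}
\end{gather}
\end{lemma}
\begin{proof}
The first estimate follows from \eqref{eq:chi} and \eqref{eq:wells} with $r=2\sqrt\sigma$. By \eqref{eq:T}, $\dive(\chi T)=\eps^{-1}(\chi f\,Du+TD\chi)$. By \eqref{eq:chi}, $|T|\le C\tau\eps$ a.e.\ where $D\chi\neq0$. So \eqref{eq:force} follows from the Cauchy-Schwarz inequality, and \eqref{eq:force2} then follows from Lemma \ref{lem:tails}.
\end{proof}

The last lemma is a weighted Hessian estimate, of a kind familiar for degenerate elliptic equations (\textit{e.g.}, \cite{CM}).

\begin{lemma}\label{lem:hess}
Let $\phi:=|Du|^2/(2+|Du|^2)$. For every cut-off $\zeta$,
\[
\int\zeta^2\phi\,|D^2u|^2\le C\int\zeta^2e+o(1).
\]
\end{lemma}
\begin{proof}
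We have $D\phi=\phi_1D^2u\,Du$, with a scalar $\phi_1\ge0$ such that $\phi_1|Du|^2\le2\phi$. We test the first identity in \eqref{eq:divY} with $\zeta^2\phi$ and discard the non-negative term $\zeta^2\phi_1|D^2u\,Du|^2$. By Young's inequality, and since $\phi\le\min\{1,e\}$,
\[
\int\zeta^2\phi|D^2u|^2\le C\int\big(\zeta^2\phi(Lu)^2+|D\zeta|^2|Du|^2\big)\le C\int\zeta^2W'(u)^2+O(\eps^2).
\]
Under (W2) we have $|W'|^2\le CW$, and the proof is complete.

Under (W1) let $\Psi:=W'-W'(b+1)$ on $(b+1,\infty)$, $\Psi:=W'-W'(a-1)$ on $(-\infty,a-1)$, and $\Psi:=0$ in between. Then $|W'|^2\le2\Psi^2+CW$, $\Psi'\ge0$ and $\Psi W'\ge\Psi^2$. The first equality in \eqref{eq:test}, with $\varphi=\zeta^2$, gives
\[
\int\zeta^2\Psi(u)^2\le C\int_{\{\Psi(u)\ne0\}}\big(f^2+|D\zeta|^2|Du|^2\big).
\]
This is $O(\eps^2)$, because $e\ge c$ where $\Psi(u)\ne0$.
\end{proof}

\section{Proof of Theorem \ref{th:equi}}\label{sec:p1}
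We take $\tau=1$. Fix a compact $K\subset\Omega$ and $r_0\in(0,1)$ with $r_0<\dist(K,\partial\Omega)$. For $\Gamma\geq1$ let $K_{\eps,\Gamma}$ be the set of those $x\in K$ such that
\begin{equation}\label{eq:good1}
\xi_\eps^+(B_r(x))\le\eps^{\gamma/2}\hmu(B_r(x)),\qquad|\Fe|(B_r(x))\le\Gamma\Lambda_\eps\hmu(B_r(x))
\end{equation}
for all $r\le r_0$, and
\begin{equation}\label{eq:good2}
\hmu(B_\eps(x))\ge\eps^{n-1}/\Gamma .
\end{equation}
We claim that
\begin{equation}\label{eq:bad}
\lim_{\Gamma\to\infty}\limsup_{\eps\to0}\hmu(K\setminus K_{\eps,\Gamma})=0 .
\end{equation}
By (V3), Lemma \ref{lem:wells} and \eqref{eq:force2}, the set where \eqref{eq:good1} fails has $\hmu$-measure $O(\eps^{\gamma/2}+1/\Gamma)$.

To treat \eqref{eq:good2}, tile $\R^n$ by cubes $Q$ of diameter $\eps$. A point where \eqref{eq:good2} fails lies in a cube with $\hmu(Q)<\eps^{n-1}/\Gamma$. Fix $r\in(0,\rho]$ and put $v:=\min\{(2w/r-1)_+,1\}$. Then $v=1$ on $\mathcal C_r$, and $v+|Dv|\le C_r\chi e$ for small $\eps$. The Sobolev inequality in $Q$ gives $|Q\cap\mathcal C_r|^{(n-1)/n}\le C_r\hmu(Q)$. For the cubes in question we deduce that
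\[
\eps^{-1}|Q\cap\mathcal C_r|\le C_r\Gamma^{-1/(n-1)}\hmu(Q).
\]
On $\mathcal C_r$ we have $e\le\xi_++C$. By Lemma \ref{lem:wells}, the total $\hmu$-measure of these cubes is therefore at most $O(r)+C_r\Gamma^{-1/(n-1)}+o(1)$. Letting $\eps\to0$, then $\Gamma\to\infty$, then $r\to0$, we obtain \eqref{eq:bad}.

Now let $x\in K_{\eps,\Gamma}$, and write $m(r):=\hmu(B_r(x))$ and $\widehat\xi_\eps:=\chi\xi_\eps$. We integrate the divergence of $y\mapsto\chi T(y)(y-x)$ over $B_r(x)$. Using \eqref{eq:T} and the matrix inequality $T\le eI$, we get
\[
(n-1)m(r)-\widehat\xi_\eps(B_r(x))\le rm'(r)+r|\Fe|(B_r(x)).
\]
Divide by $rm(r)$ and integrate from $\eps$ to $s\in[\eps,r_0]$. By \eqref{eq:good1} and \eqref{eq:good2},
\begin{equation}\label{eq:mono}
\int_\eps^s\frac{\widehat\xi_\eps^-(B_r(x))}{m(r)}\,\frac{dr}r\le\log\frac{\Gamma m(s)}{s^{n-1}}+\eps^{\gamma/2}\Le+\Gamma\Lambda_\eps .
\end{equation}
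For $s=r_0$ and fixed $\Gamma$, the right-hand side is at most $C_\Gamma\Le^{1/2}$, uniformly in $x$. Since $\int_\eps^{r_0}dr/r\sim\Le$, there is a radius $r\in(\eps,r_0)$ with
\[
\widehat\xi_\eps^-(B_r(x))\le C_\Gamma\Le^{-1/2}\hmu(B_r(x)).
\]
By (V3), $\widehat\xi_\eps^-(K_{\eps,\Gamma})\to0$. Since $\xi_\eps^-\le\mu_\eps$, it follows from \eqref{eq:bad} and \eqref{eq:trunc} that $\xi_\eps^-(K)\to0$. The positive part was estimated in Lemma \ref{lem:wells}.\qed

\section{Proof of Theorem \ref{th:comp}}\label{sec:p2}
We pass to a subsequence along which $V_\eps\to V$ and $\Le\Ge(u_\eps)$ converges to some number $G$. Then $\mu_\eps\rightharpoonup\mu:=c_0\|V\|$. Moreover $\Ge(u_\eps)\to0$ and $\Lambda_\eps$ is bounded. By Theorem \ref{th:equi}, \eqref{eq:T} and \eqref{eq:trunc}, for every fixed $\tau$ and every $X\in C^1_c(\Omega,\R^n)$,
\begin{equation}\label{eq:fv}
c_0\,\delta V(X)=\lim_{\eps\to0}\int\chi T:\nabla X=-\lim_{\eps\to0}\int X\cdot d\Fe .
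\end{equation}

\emph{Step 1: rectifiability.} By \eqref{eq:fv} and \eqref{eq:force2}, $\delta V$ is a Radon measure. We use the notation of Section \ref{sec:p1}. The left-hand side of \eqref{eq:mono} is non-negative, so there is $c_\Gamma>0$ such that
\[
\hmu(B_s(x))\ge c_\Gamma s^{n-1}\qquad\text{for }x\in K_{\eps,\Gamma},\ \eps\le s\le r_0.
\]
Let $K_\Gamma$ be the closed set of all $x\in K$ with $\mu(\overline B_s(x))\ge c_\Gamma s^{n-1}$ for every $s<r_0$. It contains every accumulation point of the sets $K_{\eps,\Gamma}$ as $\eps\to0$. Hence a compact subset of $K\setminus K_\Gamma$ misses $K_{\eps,\Gamma}$ for small $\eps$, and
\[
\mu(\operatorname{int}K\setminus K_\Gamma)\le\limsup_{\eps\to0}\hmu(K\setminus K_{\eps,\Gamma}).
\]
By \eqref{eq:bad}, $\mu$ has positive lower density $\mu$-a.e. So $V$ is rectifiable by (V1).

\emph{Step 2: the level sets in the core.} In the rest of this section, functions $g\in C_c(a,b)$ are extended by zero under (W1) and periodically under (W2). We claim that for every cut-off $\varphi$
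\begin{equation}\label{eq:levels}
\lim_{\eps\to0}\int\varphi\,g(u)|Du|=\int_a^bg\,ds\int\varphi\,d\|V\| .
\end{equation}
A related statement, for the energy built on the full matrix \eqref{eq:matrix}, is \cite[Lemma 7.1]{BeMu10}.

Suppose first that $\int_a^bg\,ds=0$, and let $\Psi(s):=(2W(s))^{-1/2}\int_a^sg(t)\,dt$. Then
\[
\Psi'(u)|Du|^2+\Psi(u)W'(u)=g(u)\sqrt{2W(u)}+2\Psi'(u)\xi .
\]
Where $g(u)\ne0$ we have $\big||Du|-\sqrt{2W(u)}\big|\le C_g|\xi|$. Hence \eqref{eq:levels} follows from \eqref{eq:test} and Theorem \ref{th:equi}.

Next, for small $r$, choose $k_r\in C_c(a,b)$ with $0\le k_r\le1$, whose support is an interval and which equals $1$ on $[a+r,b-r]$. Put $g_r:=k_r\sqrt{2W}/\int_a^bk_r\sqrt{2W}\,ds$. By \eqref{eq:wells} and Theorem \ref{th:equi},
\begin{equation}\label{eq:gr}
\limsup_{\eps\to0}\int\varphi\,\Big|\frac e{c_0}-g_r(u)|Du|\Big|\le Cr\int\varphi\,d\|V\| .
\end{equation}
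For general $g$, we apply the first case to $g-(\int_a^bg\,ds)\,g_r$, use \eqref{eq:gr}, and let $r\to0$. This proves \eqref{eq:levels}.

\emph{Step 3: the curvature bound.} Let $X\in C_c^1(\Omega,\R^n)$ with $|X|\le1$, and apply Lemma \ref{lem:tails} with $\zeta=|X|$ and fixed $\tau$. Here $\delta\to0$ and $R$ is bounded. By \eqref{eq:levels}, $\limsup\Theta_J\le\int|X|^2d\|V\|$ for each inner branch. By \eqref{eq:wells} with $r\to0$, $\Theta_J\to0$ for each outer branch. Recalling \eqref{eq:const}, we get
\[
\limsup_{\eps\to0}\frac1\Le\int|X|^2\chi^2\frac{|Du|^2}e\le\frac1\kappa\int|X|^2\,d\|V\| .
\]
By \eqref{eq:tail1}, applied with a cut-off equal to $1$ on $\spt X$, we also have $\limsup\int|X||D\chi|\le C\mu(\Omega)$, with $C$ independent of $\tau$. Hence \eqref{eq:force} and \eqref{eq:fv} give
\[
c_0|\delta V(X)|\le\Big(\frac G\kappa\int|X|^2\,d\|V\|\Big)^{1/2}+C\tau\mu(\Omega).
\]
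Let $\tau\to0$. The resulting inequality is homogeneous in $X$. It shows that $\delta V$ is represented by some $\Hv_V\in L^2(\|V\|)$ satisfying \eqref{eq:lsc}.

\emph{Step 4: integrality.} We take $\tau=1$ and may assume that $|\Fe|\rightharpoonup\omega$. At $\|V\|$-a.e.\ point $x_0$, the varifold $V$ has a tangent plane with multiplicity $\theta\in(0,\infty)$, and $\omega(\overline B_s(x_0))=O(s^{n-1})$ as $s\to0$. Fix such a point. We may assume that $x_0=0$ and that the plane is $\{x_n=0\}$. Write $x=(y,t)\in\R^{n-1}\times\R$, let $D'$ denote the first $n-1$ components of $D$, and let $U:=B\times(-1,1)$, where $B$ is the unit ball of $\R^{n-1}$. Fix a small $r$ and put $g:=g_r$.

We blow up along a diagonal sequence. Choose $s_k\to0$ and then $\eps_k$ so small that $\eta_k:=\eps_k/s_k\to0$, and set $u_k(x):=u_{\eps_k}(s_kx)$. The functions $e,\xi,\chi,T,Du,D^2u$ are composed with the same dilation. Integrals are now taken with respect to $\eta_k^{-1}dx$, and the force $\mathbf F_k:=\dive(\chi T)\eta_k^{-1}dx$ has mass $s_k^{2-n}|\mathbf F_{\eps_k}|(s_kU)$ in $U$. If $\eps_k$ is small enough, we have:
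\begin{itemize}
\item[(a)] the varifolds of $u_k$ converge to the plane $\{t=0\}$ with multiplicity $\theta$, and in particular $\int_U|D'u_k|^2\to0$;
\item[(b)] $\int_U\big(|\xi|+(1-\chi)e\big)\to0$ and $|\mathbf F_k|(U)\to0$;
\item[(c)] $\limsup\int_U\phi|D^2u_k|^2\le C\theta$;
\item[(d)] $\limsup\int_U\big|e/c_0-g(u_k)|D_nu_k|\big|\le C\theta r$.
\end{itemize}
Here (c) comes from Lemma \ref{lem:hess}, and (d) from \eqref{eq:gr} and (a).

Take $\psi\in C^1_c(-1,1)$ with $0\le\psi\le1$ and $\psi=1$ on $[-\frac12,\frac12]$, and set
\[
m_k(y):=\frac1{c_0\eta_k}\int_{-1}^1\psi\,\chi e\,dt,\qquad N_k(y):=\int_{-1/2}^{1/2}g(u_k)|\partial_tu_k|\,dt .
\]
Integrating the first $n-1$ components of $\dive(\chi T)$ against $\psi(t)\,dt$, we find
\[
\nabla m_k=\dive X_k+b_k,\qquad X_k:=\frac1{c_0\eta_k}\int_{-1}^1\psi\chi\,D'u_k\otimes D'u_k\,dt,
\]
with $\|b_k\|_{L^1(B)}\le C|\mathbf F_k|(U)+C_\psi\int_Ue$. By (a), (b) and Lemma \ref{lem:allard}, $m_k\to\theta$ in $L^1_{\rm loc}(B)$. With (d) this gives $\limsup\int_{\frac12B}|N_k-\theta|\,dy\le C\theta r$.

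By Chebyshev's inequality we can therefore choose $y_k\in\frac12B$ such that, for large $k$, $|N_k(y_k)-\theta|\le C\theta r$ and the following holds on the segment $\{y_k\}\times(-1,1)$. With respect to $\eta_k^{-1}dt$:
\begin{itemize}
\item the integrals of $\phi|D^2u_k|^2$ are bounded;
\item the integrals of $|\xi|+|D'u_k|^2$ tend to zero;
\item the integrals of $e$ over $\{|t|>\frac14\}$ tend to zero.
\end{itemize}
Let $q_k(t):=u_k(y_k,\eta_kt)$. The map $p\mapsto|p|\,p/\sqrt{2+|p|^2}$ of $\R^n$ has a uniformly continuous inverse. It sends $Du_k$ to $\sqrt\phi\,Du_k$, and $|D(\sqrt\phi\,Du_k)|\le C\sqrt\phi\,|D^2u_k|$. By the first property, the functions $q_k'$ thus have a common modulus of continuity. By the second,
\[
\int_{-1/\eta_k}^{1/\eta_k}\big|\tfrac12|q_k'|^2-W(q_k)\big|\,dt\to0.
\]
It follows that, for large $k$, the function $q_k$ has no critical point in $I_k:=[-1/(2\eta_k),1/(2\eta_k)]$ with value in $\spt g$. Otherwise $W(q_k)-\frac12|q'_k|^2$ would be bounded below by a positive constant on an interval of fixed length. By the third property, the values of $q_k$ at the endpoints of $I_k$ approach $\mathcal Z$, and so they lie outside $\spt g$.

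Hence, whenever $q_k$ enters a component of $\spt g$ within $I_k$, it crosses it completely and monotonically. Since $\int_a^bg\,ds=1$, the number $N_k(y_k)$ is an integer. Thus $\dist(\theta,\mathbb Z)\le C\theta r$ for every small $r$, and $\theta$ is an integer.\qed

\section{Proofs of Theorem \ref{th:gamma} and Corollary \ref{cor:nonlocal}}\label{sec:p3}
We write $\Sigma:=\partial E$ and start with the lower bound. Let $u_\eps\to u_E$, and pass to a subsequence along which the energies converge to their lower limit, which we may assume finite. If $\alpha=0$, the inequality follows from Theorem \ref{th:MM}. If $\alpha>0$, Theorem \ref{th:comp} provides an integral varifold $V$. By Theorem \ref{th:MM}, $\|V\|\ge\Ha^{n-1}\res(\Omega\cap\Sigma)$, and by (V2), $\Hv_V=\Hv_\Sigma$ at $\Ha^{n-1}$-a.e.\ point of $\Omega\cap\Sigma$. Therefore
\begin{equation}\label{eq:lower}
\begin{split}
\liminf_{\eps\to0}(\Pe+\alpha_\eps\Ge)(u_\eps)&\ge\int_\Omega\big(c_0+\alpha\kappa c_0^2|\Hv_V|^2\big)\,d\|V\|\\
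&\ge\int_{\Omega\cap\Sigma}\big(c_0+\alpha\kappa c_0^2|\Hv_\Sigma|^2\big)\,d\Ha^{n-1}.
\end{split}
\end{equation}

For the upper bound it is enough to treat smooth $\Sigma$, and to prove the inequality with $\overline\Omega\cap\Sigma$ as domain of integration. The general case then follows by approximating $\Sigma$ in $C^2$, since the upper $\Gamma$-limit is lower semicontinuous and $\Ha^{n-1}(\Sigma\cap\partial\Omega)=0$. As in \cite{BFP}, we correct the optimal profile by a term depending on the curvature. We choose the correction so as to spread the force evenly.

Let $d$ be the signed distance from $\Sigma$, positive in $E$. Extend $H:=\Delta d|_\Sigma$ constantly along the normal lines, so that $\nabla H\cdot\nabla d=0$ and $|H|=|\Hv_\Sigma|$ on $\Sigma$. Let $q$ solve $q'=\sqrt{2W(q)}$ with $q(0)=(a+b)/2$. Then $\int_\R|q'|^2dt=c_0$. The function $\varrho:=q''/q'$ is bounded, and it is Lipschitz because $\varrho'=W''(q)-\varrho^2$. It tends to $\sqrt{W''(a)}$ at $-\infty$ and to $-\sqrt{W''(b)}$ at $+\infty$.

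Fix $\eta\in(0,1)$. For small $\eps$ the set $I:=\{|q'|^2>\eps^{1-\eta}\}$ is then an interval, of length
\[
|I|=(1-\eta+o(1))\,\Le/\kappa .
\]
Choose $\omega\in C_c(I)$ with $0\le\omega\le(1+\eta)/|I|$ and $\int_I\omega\,dt=1$. Define $\psi\in C^2(\R)$ by $\psi(0)=0$ and
\begin{equation}\label{eq:psi}
|q'(t)|^2\psi'(t)=\int_{-\infty}^t\big(c_0\omega-|q'|^2\big)\,ds .
\end{equation}
The right-hand side is bounded by $c_0$. Outside $I$ it is, up to sign, a tail of $\int|q'|^2ds$, and hence bounded by $C|q'(t)|^2$. It follows that
\[
|q'|^2(|\psi'|+|\psi''|)\le C,\qquad|\psi'|\le C\eps^{\eta-1},
\]
and that $|\psi'|+|\psi''|\le C$ outside $I$.

Take $t_\eps:=N\Le$, with $N$ fixed and so large that $q'(t)\le\eps^2$ for $|t|\ge t_\eps$. With $t=d(x)/\eps$ we set
\[
u_\eps:=q(\vartheta),\qquad\vartheta:=t+\eps H\psi(t)\qquad\text{on }\{|t|\le t_\eps\}.
\]
On $\{t_\eps\le|t|\le t_\eps+1\}$ we interpolate between $q(\vartheta)$ and $u_E$ by a fixed smooth cut-off in $t$, and beyond this layer we put $u_\eps:=u_E$. Then $u_\eps\in C^2(\R^n)$ and $u_\eps-u_E\to0$ in $L^1$. In the layer $f$ and $\sqrt e$ are $O(\eps^2)$, so its contribution is negligible.

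Put $\eps_1:=\eps^\eta\Le$. On $\{|t|\le t_\eps\}$ we have $\vartheta-t=O(\eps_1)$ and $\Delta d=H+O(\eps\Le)$, and
\begin{align*}
D\vartheta&=(1+\eps H\psi')\nabla d+\eps^2\psi\nabla H,\\
L\vartheta&=\eps(1+\eps H\psi')\Delta d+\eps H\psi''+\eps^3\psi\Delta H .
\end{align*}
Hence $|D\vartheta|=1+O(\eps_1)$ and $q'(\vartheta)=q'(t)(1+O(\eps_1))$, and
\begin{align*}
|q'(t)|^2(|D\vartheta|^2-1)&=2\eps H|q'(t)|^2\psi'+O(\eps\eps_1),\\
|q'(t)|^2L\vartheta&=\eps H|q'(t)|^2(1+\psi'')+O(\eps\eps_1).
\end{align*}
On the other hand,
\[
f=-q'(\vartheta)\big[\varrho(\vartheta)(|D\vartheta|^2-1)+L\vartheta\big],\qquad e=\tfrac12|q'(\vartheta)|^2(1+|D\vartheta|^2).
\]
Combining these formulas with \eqref{eq:psi}, we obtain $e=|q'(t)|^2(1+O(\eps_1))$ and
\[
f\sqrt e=-\eps H\big[(|q'|^2\psi')'+|q'|^2\big]+O(\eps\eps_1)=-\eps c_0H\omega(t)+O(\eps\eps_1).
\]
We integrate in normal coordinates and use $\int_I\omega^2dt\le(1+\eta)/|I|$. This gives $\mu_\eps\rightharpoonup c_0\Ha^{n-1}\res\Sigma$ in $\R^n$, and
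\[
\limsup_{\eps\to0}\Le\,\Ge(u_\eps)\le\frac{1+\eta}{1-\eta}\,\kappa c_0^2\int_{\overline\Omega\cap\Sigma}|\Hv_\Sigma|^2\,d\Ha^{n-1}.
\]
Since $\eta$ is arbitrary, Theorem \ref{th:gamma} follows.\qed

\medskip
For Corollary \ref{cor:nonlocal} we use the non-local effect of a cusp, found in \cite{BDP} for the relaxed elastica functional and discussed in \cite{Mu}. Let $E:=\{x_1>0,\ |x_2|<x_1^3\}$ and
\[
F_0:=\int_{B_1\cap\partial E}(c_0+\kappa c_0^2|\Hv_{\partial E}|^2)\,d\Ha^1<\infty.
\]
We claim that $\mathcal F^-(E,B_1)>F_0$. Suppose not, and apply \eqref{eq:lower}, with $\Sigma=\partial E\setminus\{0\}$, to an optimal sequence. Equality must hold, so $\|V\|=\Ha^1\res(B_1\cap\partial E)$. But the first variation of this varifold has an atom at the origin, which contradicts Theorem \ref{th:comp}.

Now put $\Omega_1:=B_r$ and $\Omega_2:=B_1\setminus\overline B_{r/2}$, with $r\in(0,1)$. Near $\overline\Omega_2$ the set $E$ agrees with a bounded $C^2$ set, so $\mathcal F^+(E,\Omega_2)\le F_0$ by Theorem \ref{th:gamma}. In $\Omega_1$ we approximate $E$ by the $C^2$ sets $\{|x_2|<(x_1)_+^3+1/j\}$, truncated and smoothed outside $B_2$. Theorem \ref{th:gamma} and lower semicontinuity give $\mathcal F^+(E,\Omega_1)\le Cr$. The corollary follows on taking $r$ small.\qed

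\end{document}
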